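\documentclass[12pt]{amsart}

\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ac}{\mathcal A}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Growth of bounded minimal surfaces]{Sharp volume and curvature growth in the Calabi--Yau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly the volume and the curvature of a complete bounded minimal surface can grow. Such a surface exists in $\R^3$, with geodesic balls of large radius $r$ having area at most $v(r)$, if and only if $\int^\infty r\,dr/\log v(r)<\infty$. It exists with Gaussian curvature $K\geq-C(1+r)^{\alpha}$ if and only if $\alpha>4$. In $\R^4$ the condition is $\alpha>2$, which is the threshold suggested by the Omori--Yau principle. The proofs consist of a new maximum principle for surfaces of $\R^3$ and two new constructions of complete bounded minimal surfaces, the first of which is given by explicit series.
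\end{abstract}

\maketitle

\section{Introduction}

If $X:M\to\R^n$ is a bounded minimal immersion, then $|X|^2$ is a bounded function whose Laplacian is a positive constant. Maximum principles at infinity therefore restrict the intrinsic geometry of complete bounded minimal submanifolds. Al\'\i as, Caminha and do Nascimento used such a principle to exclude polynomial volume growth and to estimate the extrinsic radius under exponential growth (Corollary 4.4 in \cite{ACN}). The strongest known restriction on the volume comes from Grigor'yan's test for stochastic completeness \cite{Gr,PRS}, which excludes even the growth $\exp(Cr^2\log r)$. As for the curvature, the principle of Omori and Yau \cite{Om,Ya75}, as extended by Chen and Xin \cite{CX}, excludes a lower bound of order $-r^2\log^2r$.

On the other hand, Nadirashvili \cite{Na} disproved a conjecture of Calabi by constructing a complete bounded minimal disk in $\R^3$. Yau \cite{Ya00} then asked about the geometry of such surfaces. He pointed out that their curvature must be unbounded, and asked for their precise asymptotic behavior. Much is now known about properness, topology, conformal type and symmetries \cite{MM,FMM,ADFL,AF}, and Colding and Minicozzi \cite{CM08} proved that examples of finite topology cannot be embedded. Area growth of surfaces which are proper in Euclidean space has recently been studied in \cite{CM26,CMM}. To our knowledge, however, no construction of a complete bounded minimal surface in $\R^3$ has come with an upper bound for the growth of its area or of its curvature. It was thus unknown whether the restrictions above are anywhere near the truth.

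In this paper we show that the restriction on the volume is exact, whereas the one on the curvature has the wrong exponent in $\R^3$. In Section \ref{sec:mp} we prove a maximum principle for surfaces of $\R^3$ which allows a lower curvature bound of order $-r^4\log^2r$ (Theorem \ref{thm:mp}). It extends to this range the mean curvature estimates of \cite{JX,PRS}, and shows that a complete minimal surface obeying such a bound lies in no solid cylinder (Corollary \ref{cor:H}).

In Section \ref{sec:vol} we show that every bound on the volume growth which is not excluded by Grigor'yan's test is satisfied by a complete bounded minimal disk of $\R^3$ (Theorem \ref{thm:vol}). The same construction gives the exact condition on the curvature in $\R^4$ (Theorem \ref{thm:R4}). It uses no approximation theorem, and it contains a short new proof of the existence of complete bounded minimal disks. Finally, in Section \ref{sec:curv} we construct a complete bounded minimal surface in $\R^3$ with a lower curvature bound of order $-r^4\log^{16}r$ (Theorem \ref{thm:tree}). Hence the critical exponent in Yau's question is $4$ in $\R^3$ and $2$ in higher codimension (Corollary \ref{cor:exp}). We do not determine the critical power of the logarithm in $\R^3$, and we do not claim that our examples are proper in a ball.

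\section{The maximum principle}\label{sec:mp}

All manifolds are connected and have no boundary. We write $B(p,r)$ for geodesic balls, and also use $r$ for the intrinsic distance to a fixed point. The letters $C,c$ stand for positive constants which may change from line to line.

We first recall what is known on an arbitrary complete manifold. Suppose that $\vol(B(p,r))\leq v(r)$ for large $r$, where $v\geq2$ is nondecreasing and $\int^\infty r\,dr/\log v(r)=\infty$. Then $M$ is stochastically complete (Theorem 9.1 in \cite{Gr}). By \cite{PRS}, this means that every smooth function $u$ with $u^*=\sup u<\infty$ satisfies
\begin{equation}\label{eq:wmp}
\inf\{\Delta u(x);\,u(x)>u^*-\gamma\}\leq0
\end{equation}
for all $\gamma>0$. By volume comparison, this applies to surfaces with $K\geq-G(r)^2$, where $G>0$ is nondecreasing and $\int^\infty dr/G=\infty$, since then $\vol(B(p,r))\leq Ce^{rG(r)}$.

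For a surface of $\R^3$ and a function coming from the ambient space, one can essentially replace $G^2$ by $G^4$. We denote the second fundamental form by $A$ and the mean curvature by $H$, so that $|A|^2=4H^2-2K$.

\begin{theorem}\label{thm:mp}
Let $X:M\to\R^3$ be a complete immersed surface with bounded mean curvature. Assume that $K\geq-G(r)^4$, where $G\geq2$ is nondecreasing and
\begin{equation}\label{eq:G}
\int^{\infty}\frac{dr}{G(r)\sqrt{\log G(r)}}=\infty.
\end{equation}
Let $F\in C^\infty(\R^3)$ have bounded Hessian, and let $u=F\circ X$ be bounded above. If $\gamma>0$ and $|DF|\circ X$ lies between two positive constants on $\{u>u^*-\gamma\}$, then \eqref{eq:wmp} holds.
\end{theorem}

\begin{proof}
Suppose not. After decreasing $\gamma$, we have $\Delta u\geq\gamma$ on $\{u>u^*-\gamma\}$. For small $a>0$, put $\Lambda=\log(1/a)$ and $L=\sqrt{a\Lambda}$.

\smallskip\noindent{\bf Claim.} {\em There are $\mu,a_0>0$ with the following property. If $a\leq a_0$, $u(p)>u^*-\gamma/2$ and $|A|\leq1/a$ on $B(p,1)$, then $u>u(p)+\mu a/8$ at some point of $B(p,4L)$.}
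\smallskip

Assume the claim for the moment. Let $a(r)=a_1G(r+1)^{-2}$, with $a_1$ so small that $a(r)\leq a_0$ and $|A|\leq1/a(r)$ up to distance $r+1$ from the base point. Take $p_0$ with $u(p_0)>u^*-\gamma/2$, and set $r_0=r(p_0)$ and $r_{k+1}=r_k+4L(r_k)$. The claim gives points $p_k$ with $r(p_k)\leq r_k$ and $u(p_{k+1})>u(p_k)+\mu a(r_k)/8$. Hence $\sum a(r_k)<\infty$, which forces $r_k\to\infty$. Since $\sqrt{a/\Lambda}$ is nonincreasing in $r$, we get
$$\int_{r_0}^\infty\sqrt{a/\Lambda}\,dr\leq\sum_k4L(r_k)\sqrt{a(r_k)/\Lambda(r_k)}=4\sum_ka(r_k)<\infty,$$
contrary to \eqref{eq:G}.

We now prove the claim. The constants $C$ will depend only on $\gamma$ and on the bounds for $F$ and $H$. We shall choose small numbers $\varepsilon,c_1,\mu,a_0$, in this order. If the conclusion fails, then
$$w=u(p)+\mu a/8-u\geq0\quad\text{on }B(p,4L).$$
On this ball, $\Delta w\leq-\gamma$, $|\nabla w|\leq C$ and $|\mathrm{Hess}\,w|\leq C/a$. Taylor's formula along geodesics of length $\sqrt{aw}$ shows that $|\nabla w|\leq C\sqrt{w/a}$ at those points of $\overline B(p,3L)$ where $w\leq a$. Choose coordinates in which $DF(X(p))$ is vertical. Then $\nu=|\nabla x_3|$, which is the length of the horizontal part of the unit normal, satisfies
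\begin{equation}\label{eq:nu}
\nu\leq C(|\nabla w|+L).
\end{equation}
We can thus fix $\varepsilon<1/2$ such that $\nu\leq1/2$ on $\overline B(p,3L)\cap\{w\leq\varepsilon a\}$.

Let $\mu<\varepsilon$, and let $\Omega$ be the component of $B(p,3L)\cap\{w<\varepsilon a\}$ containing $p$. The map $\Pi=(x_1,x_2)$ is a local diffeomorphism near the compact set $\overline\Omega$, though it need not be injective. It induces a flat metric $g_0$, and the metric $g$ of $M$ satisfies $g_0\leq g\leq4g_0$ on $\overline\Omega$. Measuring paths in $\Omega$ with $g_0$, let $\delta$ be the distance to $p$ and $d$ the distance to $\partial\Omega$. Each $x\in\Omega$ is the center of a flat disk of radius $d(x)$ on which $\Pi$ is injective. In particular, $d\leq3L$.

If $y\in\overline\Omega$ and $\rho_y=|\Pi-\Pi(y)|$, then at the points of $\Omega$ where $\rho_y>0$ we have, for small $a_0$,
\begin{equation}\label{eq:rho}
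\frac1{2\rho_y}\leq\Delta\rho_y\leq\frac2{\rho_y},\qquad\Delta\log\rho_y\leq\frac{\nu^2}{\rho_y^2}+\frac{2|H|\nu}{\rho_y}\leq\frac{2\nu^2}{\rho_y^2}+C.
\end{equation}
At each $x\in\Omega$, these functions give smooth functions touching $d$ and $\delta^2$ from above. For $d$ we take $\rho_y$, where $y\in\partial\Omega$ is the endpoint of a shortest segment from $x$. For $\delta^2$ we take $\rho_p^2$ if $\delta(x)\leq d(x)/2$. Otherwise we take $(\delta(y')+\rho_{y'})^2$, where $y'$ minimizes $\delta$ on the circle of radius $d(x)/2$ around $x$. In the sense of these upper barriers, \eqref{eq:rho} gives
\begin{equation}\label{eq:delta}
\Delta\delta^2\leq C_1L/d\quad\text{wherever }\delta\leq L,
\end{equation}
with $C_1$ an absolute constant.

Set $d_0=c_1a$, $s=C_1\mu L/\Lambda$ and $d_1=4s/\gamma$. For small $a_0$ we have $1<d_1/d_0\leq1/a$. Define
$$\theta(\rho)=2s\big(d_1\log(\rho/d_1)+d_1-\rho\big)\quad\text{for }d_0\leq\rho\leq d_1,$$
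and extend $\theta$ continuously by constants. It is nondecreasing and nonpositive. Since $2sd_1=8C_1^2\mu^2a/(\gamma\Lambda)$, we have $\theta\geq-2sd_1\Lambda>-\mu a/8$ for small $\mu$. Consider on $\Omega$ the function
$$\Psi=w-\frac{w^2}{2a}+\frac{\mu}{\Lambda}\delta^2+\theta(d).$$
(Correcting a logarithm by the square of a height is an idea from \cite{CKMR}.) Clearly $\Psi(p)\leq\mu a/8$. A point with $d\leq d_0$ is within $2d_0$ of $\{w=\varepsilon a\}$ or of $\partial B(p,3L)$. For small $c_1$, it therefore has $w\geq\varepsilon a/2$ or $\delta\geq L$, and each of these inequalities implies $\Psi>\mu a/8$. So $\Psi$ attains its minimum at a point where $d>d_0$ and $\delta<L$.

At this point, by \eqref{eq:delta} and again in the sense of upper barriers,
$$0\leq\Delta\Psi\leq-\frac\gamma2-\frac{|\nabla w|^2}a+\frac sd+\Delta\theta(d).$$
If $d\geq d_1$, the zero function is an upper barrier for $\theta(d)$ and $s/d\leq\gamma/4$, a contradiction. If $d_0<d<d_1$, then \eqref{eq:rho} and \eqref{eq:nu} give
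$$\frac sd+\Delta\theta(d)\leq2sd_1\Big(\frac{2\nu^2}{d_0^2}+C\Big)\leq\frac{C\mu^2}{c_1^2}\Big(\frac{|\nabla w|^2}a+1\Big),$$
which is also a contradiction when $\mu$ is small.
\end{proof}

The following application should be compared with \cite{JX,PRS,ABD}.

\begin{corollary}\label{cor:H}
Let $X:M\to\R^3$ be a complete immersed surface with $K\geq-C(1+r)^4\log^2(2+r)$.
\begin{enumerate}[$(a)$]
\item If $X(M)$ lies in a ball of radius $R$, then $\sup|H|\geq1/R$.
\item If $X(M)$ lies in a solid circular cylinder of radius $R$, then $\sup|H|\geq1/(2R)$.
\end{enumerate}
In neither case can $X$ be minimal.
\end{corollary}

\begin{proof}
We may assume that $H$ is bounded. Condition \eqref{eq:G} holds for $G=C(1+r)\sqrt{\log(2+r)}$. In (a) take $F=|x|^2$, for which $\Delta u\geq4-4R|H|$. In (b) take $F=x_1^2+x_2^2$, for which $\Delta u\geq2-4R|H|$. In both cases $|DF|=2\sqrt F$ and $u^*>0$, so Theorem \ref{thm:mp} applies with $\gamma=u^*/2$.
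\end{proof}

\section{Bounded minimal disks of least volume growth}\label{sec:vol}

We shall wrap a minimal disk given by a lacunary series around a sphere. As in \cite{Na}, boundedness comes from the fact that a tangential step of length $\omega$ increases the radius by about $\omega^2$. Lacunary Weierstrass data were used by Brito \cite{Br} to obtain surfaces in a slab, and the use of two interlaced series to avoid zeros appears in \cite{RU}. The recursion \eqref{eq:UV} below is of the kind that produces the Rudin--Shapiro polynomials \cite{Ru}.

In this section, $\R^4=\Hq$ is the algebra of complex matrices $\left(\begin{smallmatrix}a&-\bar b\\b&\bar a\end{smallmatrix}\right)$, and matrices carry the operator norm. Let $\Re$ be the projection of $M_2(\mathbb C)=\Hq\oplus i\Hq$ onto $\Hq$. The determinant is the complexification of the Euclidean quadratic form of $\Hq$, so matrices of rank one are null vectors. Hence, if a column $\psi$ and a row $\chi$ are holomorphic and have no zeros on the unit disk $\mathbb D$, then
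\begin{equation}\label{eq:W}
X=\Re\int_0^z\psi\chi\,dz
\end{equation}
is a conformal minimal immersion. Its metric and curvature satisfy
\begin{equation}\label{eq:metric}
ds=\frac12|\psi||\chi||dz|,\qquad|K|\leq\frac{8}{|\psi|^2|\chi|^2}\Big(\frac{|\psi'|^2}{|\psi|^2}+\frac{|\chi'|^2}{|\chi|^2}\Big).
\end{equation}

Let $Q\geq16$ be an integer, and let $\omega_n$, $n\geq0$, be positive numbers with
\begin{equation}\label{eq:omega}
\omega_0\leq1/Q,\qquad\omega_n/2\leq\omega_{n+1}\leq\omega_n,\qquad\sum\omega_n^2\leq1.
\end{equation}
Until we fix $Q$, all constants are absolute. Put $N_0=0$, $N_n=Q^n$ for $n\geq1$, and $b_n=(\omega_nQ^n)^{1/2}$, so that $\sqrt{Q/2}\leq b_{n+1}/b_n\leq\sqrt Q$. Given unit columns $e_n\in\mathbb C^2$, set
$$\eta_n=b_nz^{N_n}e_n,\qquad\tilde\eta_n=\eta_n^T\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad P_n=\int_0^z\sum_{\max(i,j)=n}\eta_i\tilde\eta_j\,dz.$$
The polynomial $P_n$ is traceless, has degree at most $3Q^n$, vanishes at $0$ to order at least $N_n+1$, and satisfies $|P_n|\leq C\omega_n$ on $\overline{\mathbb D}$. Let $h_n$ be the Laurent polynomial which equals $\Re P_n$ on $\partial\mathbb D$. Define $U_0=V_0=1$ and
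\begin{equation}\label{eq:UV}
U_{n+1}=U_n(1+h_n/2),\qquad V_{n+1}=(1+h_n/2)V_n.
\end{equation}
Our Weierstrass data are
\begin{equation}\label{eq:data}
\psi=\sum_{n\geq0}U_n\eta_n,\qquad\chi=\sum_{n\geq0}\tilde\eta_nV_n.
\end{equation}

\begin{lemma}\label{lem:bounded}
The series \eqref{eq:data} define holomorphic functions on $\mathbb D$, and the map \eqref{eq:W} is bounded.
\end{lemma}

\begin{proof}
On $\partial\mathbb D$, $h_n$ is an imaginary quaternion, so $|1+h_n/2|^2=1+|h_n|^2/4$. Also, $|h_n'|\leq C\omega_nQ^n$ there, by Bernstein's inequality. Thus, on $\partial\mathbb D$ and for $i<n$,
\begin{equation}\label{eq:Uest}
|U_n|\leq C,\qquad|U_n-U_i|\leq C(n-i)\omega_i,\qquad|U_n'|\leq C\omega_nQ^n,
\end{equation}
and likewise for $V_n$. The exponents occurring in $U_n$ and $V_n$ have modulus at most $3\sum_{j<n}Q^j\leq N_n/4$. So the $n$-th terms in \eqref{eq:data} are polynomials, and by the Schwarz lemma
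\begin{equation}\label{eq:terms}
|U_n\eta_n|+|\tilde\eta_nV_n|\leq Cb_n|z|^{N_n/2}.
\end{equation}
This proves the first assertion.

Next, consider the polynomials
$$E_n=\int_0^z\sum_{\max(i,j)=n}U_i\eta_i\tilde\eta_jV_j\,dz-U_nP_nV_n.$$
We have $E_0=0$, $E_n(0)=0$ and
$$E_n'=\sum_{\max(i,j)=n}(U_i\eta_i\tilde\eta_jV_j-U_n\eta_i\tilde\eta_jV_n)-U_n'P_nV_n-U_nP_nV_n'.$$
Since $\omega_ib_i\leq(8/Q)^{(n-i)/2}\omega_nb_n$ for $i<n$, \eqref{eq:Uest} gives on $\partial\mathbb D$
$$|E_n'|\leq C\sum_{i<n}(n-i)\omega_ib_ib_n+C\omega_n^2Q^n\leq C\omega_n^2Q^n.$$
As $E_n'$ vanishes at $0$ to order at least $N_n/2$, the Schwarz lemma and integration along radii give $|E_n|\leq C\omega_n^2$. On $\partial\mathbb D$ the matrices $U_n,V_n$ belong to $\Hq$, whence
$$\Re(U_nP_nV_n)=U_nh_nV_n=U_{n+1}V_{n+1}-U_nV_n+O(\omega_n^2).$$
Let $X_k$ be given by \eqref{eq:W}, with both series cut off after the index $k$. Summing over $n\leq k$, we find
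$$X_k=U_{k+1}V_{k+1}-1+O\Big(\sum\omega_n^2\Big)\quad\text{on }\partial\mathbb D.$$
So the harmonic maps $X_k$ are uniformly bounded on $\mathbb D$, and they converge to $X$.
\end{proof}

To estimate the metric, we cover $\mathbb D$ by the sets
$$\Ac_0=\{|z|\leq e^{-1/Q}\},\qquad\Ac_k=\{Q^{-k-1}\leq-\log|z|\leq Q^{-k}\},\quad k\geq1.$$

\begin{lemma}\label{lem:size}
If $Q$ is large, then on $\Ac_k$ both $|\psi|$ and $|\chi|$ lie between $c|\eta_k+\eta_{k+1}|-CQ^{-1/2}b_k$ and $Cb_{k+1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:terms}, the terms of $\psi$ with $n\neq k,k+1$ contribute at most
$$Cb_k\Big(Q^{-1/2}+\sum_{j\geq2}Q^{j/2}e^{-Q^{j-1}/2}\Big)\leq CQ^{-1/2}b_k.$$
The polynomial $U_kh_k\eta_{k+1}$ is bounded by $C\omega_kb_{k+1}\leq CQ^{-1/2}b_k$. Therefore
$$\psi=U_k(\eta_k+\eta_{k+1})+O(Q^{-1/2}b_k)\quad\text{on }\Ac_k.$$
For $k\geq1$ we have $|z|^{-Q^k}\leq e$ on $\Ac_k$. Hence the maximum modulus principle gives $|U_k|\leq C$ and $|h_j|\leq C\omega_j$ there, for $j<k$. Since $h_j$ is traceless, $\det U_k=\prod_{j<k}(1+\frac14\det h_j)$. For large $Q$ this is bounded away from zero by \eqref{eq:omega}, so $|U_k^{-1}|\leq C$. The same argument applies to $\chi$.
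\end{proof}

It remains to choose the $\omega_n$ and the $e_n$.

\begin{lemma}\label{lem:disks}
Let $G:[0,\infty)\to(0,\infty)$ be nondecreasing, with $\int_0^\infty dr/G<\infty$. There are complete bounded conformal minimal immersions of $\mathbb D$ into $\R^3$ and into $\R^4$ such that $\vol(B(0,r))\leq e^{rG(r)}$ for large $r$. The one into $\R^4$ also satisfies $K\geq-G(r)^2$.
\end{lemma}

\begin{proof}
Fix a large $Q$; constants may now depend on $Q$ and $G$. The function
$$g(r)=\sum_{j\geq0}\frac{2^{-j}}{G(\max\{r-j,0\})}$$
is nonincreasing and integrable, with $g\geq1/G$ and $g(r+1)\geq g(r)/2$. For small $\delta>0$, define $r_0=0$, $\omega_k=\delta g(r_k)$ and $r_{k+1}=r_k+\omega_k$. Then $\omega_k^2\leq2\delta\int_{r_k}^{r_{k+1}}g$, and \eqref{eq:omega} holds. Moreover $r_k\to\infty$, since otherwise $\omega_k$ would be bounded away from zero. We also have
\begin{equation}\label{eq:k}
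1/\omega_k\leq CG(r_k),\qquad k\leq r_k/\omega_k\leq Cr_kG(r_k).
\end{equation}

For $\R^4$, let $e_n$ alternate between $(1,0)^T$ and $(0,1)^T$. Then $|\eta_k+\eta_{k+1}|\geq b_k/e$ on $\Ac_k$. By Lemma \ref{lem:size}, $|\psi|$ and $|\chi|$ are comparable to $b_k$ there, and Cauchy's estimate bounds their derivatives by $CQ^kb_k$. Thus $X$ is an immersion, and \eqref{eq:metric} gives
\begin{equation}\label{eq:KR4}
|K|\leq C\omega_k^{-2}\quad\text{on }\Ac_k.
\end{equation}

For $\R^3$, let $e_n=(1,0)^T$ for all $n$, and put $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Now $h_n$ has zero diagonal, so it is fixed by the antiautomorphism $Z\mapsto JZ^TJ$. Hence $V_n=JU_n^TJ$ and $\chi=\psi^TJ$. A matrix of the form $\psi\psi^TJ$ has equal diagonal entries, so $X$ takes values in the hyperplane $\{a\in\R\}$ of $\Hq$. On the annulus
$$\Ac_k'=\{Q^{-k}/2\leq-\log|z|\leq Q^{-k}\},\qquad k\geq1,$$
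we have $|\eta_{k+1}|\leq\sqrt Qe^{-Q/2}b_k$, whence $|\psi|\geq cb_k$. To remove the zeros of $\psi$, we replace it by $\psi-\psi_*$, where $\psi_*\in\mathbb C^2$ is a small constant outside the null set $\psi(\mathbb D)$, and we keep the relation $\chi=\psi^TJ$. The lower bound on $\Ac_k'$ and the upper bound on $\Ac_k$ persist. The map $X$ stays bounded, because $\int_0^z\psi\,dz$ is bounded by \eqref{eq:terms}.

In both cases, a path crossing $\Ac_j'$ has length at least $cb_j^2Q^{-j}=c\omega_j$. So the metric is complete, and $r_k\leq Cr$ whenever $r\geq1$ and $B(0,r)$ meets $\Ac_k$. The area of $\Ac_k$ is at most $Cb_k^4Q^{-k}\leq CQ^k$. By \eqref{eq:k} and \eqref{eq:KR4}, for $r\geq1$ we obtain
$$\log\vol(B(0,r))\leq CrG(Cr)$$
and, in $\R^4$, $|K|\leq CG(Cr)^2$ on $B(0,r)$. Multiplying $X$ by a large constant gives the stated bounds.
\end{proof}

We arrive at the main results of this section.

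\begin{theorem}\label{thm:vol}
For a nondecreasing function $v:[0,\infty)\to[2,\infty)$, the following are equivalent.
\begin{enumerate}[$(a)$]
\item $\displaystyle\int^\infty\frac{r\,dr}{\log v(r)}<\infty$.
\item There is a complete bounded conformal minimal immersion $\mathbb D\to\R^3$ with $\vol(B(0,r))\leq v(r)$ for all large $r$.
\item Some Euclidean space contains a complete bounded immersed minimal submanifold, of positive dimension, with $\vol(B(p,r))\leq v(r)$ for all large $r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (b) implies (c). Also (c) implies (a), since $u=|X|^2$ violates \eqref{eq:wmp}. Assume (a), so that $\sum_i4^i/\log v(2^i)<\infty$, and let
$$G(r)=\inf\{s^{-1}\log v(s);\,s\geq\max\{r,1\}\}.$$
This function is positive and nondecreasing, and $rG(r)\leq\log v(r)$ for $r\geq1$. Furthermore,
$$\int_1^\infty\frac{dr}G\leq\sum_{j\geq0}2^j\sum_{i\geq j}\frac{2^{i+1}}{\log v(2^i)}\leq4\sum_{i\geq0}\frac{4^i}{\log v(2^i)}<\infty.$$
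Now (b) follows from Lemma \ref{lem:disks}.
\end{proof}

\begin{theorem}\label{thm:R4}
Let $G:[0,\infty)\to(0,\infty)$ be nondecreasing, and let $n\geq4$. A complete bounded minimal surface with $K\geq-G(r)^2$ exists in $\R^n$ if and only if $\int^\infty dr/G<\infty$.
\end{theorem}

\begin{proof}
If the integral diverges, apply \eqref{eq:wmp} to $|X|^2$. If it converges, use Lemma \ref{lem:disks}.
\end{proof}

\begin{remark}
For instance, the volume bound $\exp(r^2\log^{\alpha}r)$ can be achieved exactly when $\alpha>1$. Taking products, we see that condition (a) of Theorem \ref{thm:vol} is also sufficient for submanifolds of dimension $2k$ in $\R^{3k}$. Theorem \ref{thm:R4} shows that Theorem \ref{thm:mp} is false in $\R^4$.
\end{remark}

\section{On the curvature of bounded minimal surfaces}\label{sec:curv}

We now show that the exponent $4$ in Corollary \ref{cor:H} is optimal. The example is an infinite tree of nearly round spheres joined by catenoidal necks. A sphere with $m$ necks will have $|A|\leq Cm$, will take a distance of order $m^{-1/2}$ to cross, and will increase the extrinsic radius by at most $Cm^{-1}\log^2m$. Bending sheets by balanced necks is the idea behind the doubling constructions of Kapouleas \cite{Ka} and the opening of nodes of Traizet \cite{Tr}. We use the quaternionic form of the Weierstrass representation from \cite{KPP}, and include the facts that we need.

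From now on $\R^3=\im\Hq$, so that $ab=-\langle a,b\rangle+a\times b$ for $a,b\in\R^3$, and $x$ is the position vector of $\Sp$. For an $\Hq$-valued function $\psi$ on an open subset of $\Sp$, let
$$\Dc\psi=e_1\partial_{e_2}\psi-e_2\partial_{e_1}\psi,$$
where $e_1,e_2$ is an orthonormal tangent frame with $e_1e_2=x$. Equivalently, $dx\wedge d\psi=\Dc\psi\,dS$, where $dS$ is the area form. For real $u$, differentiation gives
$$\Dc u=-x\times\nabla u,\qquad\Dc(x\times\nabla u)=\Delta u+x\times\nabla u.$$
Since $\Dc$ commutes with right multiplication by constants, $\Dc-\Dc^2=\Delta$. Taking $u=-\log|x-p|$, for which $\Delta u=\frac12-2\pi\delta_p$, we see that
\begin{equation}\label{eq:Green}
\Gamma_p(x)=\frac12+\frac{x\times p}{|x-p|^2}\quad\text{satisfies}\quad\Gamma_p-\Dc\Gamma_p=2\pi\delta_p.
\end{equation}
Note that $|\Gamma_p(x)|=1/|x-p|$.

We call $\psi$ a {\em spinor} if $\Dc\psi=\psi$. In this case $d\bar\psi\wedge dx=\bar\psi\,dS$. Using also $x\,dx=-dx\,x$ and $dx\wedge dx=2x\,dS$, we find that the $\R^3$-valued form $\bar\psi\,dx\,\psi$ and its Hodge dual $\pm\bar\psi\,x\,dx\,\psi$ are closed. Thus, where $\psi\neq0$, the equation $dX=\bar\psi\,dx\,\psi$ locally defines a conformal minimal immersion, with line element $|\psi|^2|dx|$ and unit normal $\psi^{-1}x\psi$.

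Given $p\in\Sp$, we use the stereographic coordinate and the factor
$$\xi=\frac{2(x-\langle x,p\rangle p)}{1+\langle x,p\rangle}\in p^\perp,\qquad\varrho=2\Gamma_{-p}=1+\frac{p\xi}2.$$
Then $x=\varrho p\varrho^{-1}$, $\bar\varrho\,dx\,\varrho=d\xi$ and $\Gamma_p=\varrho p\xi^{-1}$. As $\varrho$ is a spinor, $\psi=\varrho f$ is one if and only if $d\xi\wedge df=0$, and then $\bar\psi\,dx\,\psi=\bar f\,d\xi\,f$. Write $\xi=e\zeta$, with $e\in p^\perp$ a unit vector and $\zeta\in\R+\R p\cong\mathbb C$. The condition says that $f$ is holomorphic in $\zeta$, where $\mathbb C$ acts on $\Hq$ from the left. For $t>0$, define
$$\iota\xi=t^2\xi/|\xi|^2,\qquad f^\sharp(\xi)=tp\xi^{-1}f(\iota\xi).$$
The next lemma describes a neck.

\begin{lemma}\label{lem:neck}
Let $f,g$ be holomorphic for $|\xi|<2t$. On $\{t/2<|\xi|<2t\}$, the functions $F_+=g+f^\sharp$ and $F_-=f-g^\sharp$ are holomorphic, and
$$\iota^*(\bar F_-\,d\xi\,F_-)=\bar F_+\,d\xi\,F_+.$$
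Up to a universal sign, the period of this form along $\{|\xi|=t\}$ is $4\pi t\im[\bar fg]$, where the brackets denote the mean value over that circle.
\end{lemma}

\begin{proof}
For $c\in\Hq$ we have $(\zeta^nc)^\sharp=t^{2n+1}\zeta^{-n-1}epc$, so $\sharp$ preserves holomorphy. Since $p\xi p=\xi$, we have $f^{\sharp\sharp}=-f$ and
$$d(\iota\xi)=t^2\xi^{-1}d\xi\,\xi^{-1}=\overline{(tp\xi^{-1})}\,d\xi\,(tp\xi^{-1}).$$
Hence $F_-^\sharp=F_+$, and the identity follows. On the circle, $F_+=g+\tau f$, where $\tau=tp\xi^{-1}$ is a unit tangent vector and $d\xi=\pm\tau\,ds$. Therefore
$$\bar F_+\,d\xi\,F_+=\bar g\,d\xi\,g+\bar f\,d\xi\,f\pm(\bar fg-\bar gf)\,ds.$$
The first two terms are closed forms on the disk, so they have no period.
\end{proof}

The necks will be placed at weighted Fekete points. The separation property (a) below is of a classical type (cf. \cite{RSZ}).

\begin{lemma}\label{lem:points}
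Let $m$ be a large multiple of $8$, $\theta\in[0,2]$ and $p_0\in\Sp$. Put $t_0=-2\theta/m$ and $t_1=\cdots=t_m=2/m$. There are $p_1,\ldots,p_m\in\Sp$ with the following properties, all constants being absolute.
\begin{enumerate}[$(a)$]
\item $|p_i-p_j|\geq c/\sqrt m$ for $0\leq i<j\leq m$.
\item $\sum_{j\neq i}t_j\Gamma_{p_j}(p_i)=1+O(1/m)$ for $0\leq i\leq m$.
\item Let $D(x)=\min\{|x-p_j|;\,t_j\neq0\}$. The oscillation of $u=-\sum_jt_j\log|x-p_j|$ on $\{D\geq1/(2m)\}$ is at most $Cm^{-1}\log m$.
\item $2\pi\sum_jt_j\delta_{p_j}\to dS$ weakly as $m\to\infty$, for any choices of $\theta$ and $p_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the configurations made of $m/8$ free orbits of the rotation of order $8$ around $p_0$, maximize
$$\sum_{1\leq i<j}\log|p_i-p_j|-\theta\sum_{j\geq1}\log|p_j-p_0|.$$
Let $W=\sum_{i\geq1}\log|x-p_i|$, and let $W_j$ be the same sum without the orbit of $p_j$. When this orbit is replaced by the orbit of $x$, the energy equals, up to a constant, $8$ times
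$$\widetilde W_j(x)=W_j(x)+(\tfrac72-\theta)\log|x-p_0|+\tfrac72\log|x+p_0|.$$
All coefficients here are at least $1$. Thus the energy tends to $-\infty$ at collisions and at the poles, a maximizer exists, and $p_j$ maximizes $\widetilde W_j$.

By symmetry, the maximizer is critical under all variations of $p_1,\ldots,p_m$. This says that the sum in (b) is real for $i\geq1$. For $i=0$ it is real by symmetry. Its real part is $\frac12\sum_{j\neq i}t_j$, which proves (b).

If $y$ is at spherical distance $d$ from $p_j$, Jensen's formula shows that the mean of $\log|x-y|$ over the circle of spherical radius $s$ around $p_j$ is
$$\log|p_j-y|+\log\cos\frac s2+\log^+\frac{\tan(s/2)}{\tan(d/2)}.$$
The coefficients in $\widetilde W_j$ add up to at most $m$. Maximality thus gives $\tan(d/2)\geq\tan(s/2)\cos^m(s/2)$ for each singular point $y$ of $\widetilde W_j$. With $s=m^{-1/2}$, we see that $p_j$ is at distance at least $c/\sqrt m$ from $\pm p_0$ and from the other orbits. This implies (a). By counting points in annuli, we deduce that for all $x\in\Sp$ and $s>0$
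\begin{equation}\label{eq:count}
\sideset{}{'}\sum_{|x-p_j|\leq s}\frac1{|x-p_j|}\leq Cms,
\end{equation}
where the prime means that one point nearest to $x$ is omitted.

If $x$ is at distance at least $1/m$ from $\pm p_0$, then for every $j\geq1$
$$W(x)\leq\widetilde W_j(x)+C\log m\leq W_j(p_j)+C\log m.$$
Near $\pm p_0$ we have $|\nabla W|\leq Cm$ by \eqref{eq:count}, so this bound for $W$ holds everywhere. Likewise $|\nabla W_j|\leq Cm$ near $p_j$, so $W\geq W_j(p_j)-C\log m$ on the circle $|x-p_j|=1/(2m)$. Hence $W\geq\max W-C\log m$ on all these circles. Since $W$ is superharmonic outside them, the same inequality holds there, and (c) follows.

Finally, $u$ is bounded in $L^2$, and $\{D<1/(2m)\}$ has area $O(1/m)$. By (c), $u$ minus a suitable constant tends to zero in $L^1$. Taking Laplacians gives (d).
\end{proof}

For such a configuration and $y=(y_1,\ldots,y_m)\in\Hq^m$, put
$$(Ty)_i=\sum_{j\geq1,\,j\neq i}t_j\Gamma_{p_j}(p_i)y_j,\qquad0\leq i\leq m.$$
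By \eqref{eq:count}, $T$ is uniformly bounded in the maximum norm.

\begin{lemma}\label{lem:linear}
For large $m$, the linear map of $\Hq^{m+1}$ given by
$$(y,\lambda)\mapsto\big((Ty)_0,\ ((Ty)_j-y_j-\lambda)_{j\geq1}\big)$$
has an inverse which is bounded in the maximum norm by an absolute constant.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $m\to\infty$, with vectors $(y,\lambda)$ of norm one whose images tend to zero. Along a subsequence, $\lambda\to\lambda_\infty$, $p_0\to p_\infty$ and, by (d), $2\pi\sum_{j\geq1}t_jy_j\delta_{p_j}\to y_\infty\,dS$ with $y_\infty$ bounded. The function
$$h(x)=\frac1{2\pi}\int\Gamma_p(x)y_\infty(p)\,dS(p)$$
is continuous, and $h-\Dc h=y_\infty$ by \eqref{eq:Green}. Cutting off the kernel near the diagonal and using \eqref{eq:count}, we get $\max_i|(Ty)_i-h(p_i)|\to0$. So $h(p_\infty)=0$, and $y_j-h(p_j)+\lambda_\infty\to0$ uniformly in $j$. By (d) again, $y_\infty=h-\lambda_\infty$, that is, $\Dc h=\lambda_\infty$. Then $\Delta h=\Dc h-\Dc^2h=\lambda_\infty$ on $\Sp$. Hence $\lambda_\infty=0$ and $h$ is constant, so $h=0$. It follows that $(y,\lambda)\to0$, a contradiction.
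\end{proof}

We can now put the pieces together.

\begin{theorem}\label{thm:tree}
There is a complete bounded minimal immersion $X:M\to\R^3$, with $M$ simply connected, such that
$$K\geq-C(1+r)^4\log^{16}(2+r).$$
\end{theorem}

\begin{proof}
It suffices to find an example of any topology, since the bound passes to the universal cover. Let
$$m_k=8\lceil(k+k_0)\log^4(k+k_0)\rceil,\qquad k\geq0,$$
where $k_0$ is large, so that $\sum1/m_k$ is small. Until the last step, constants do not depend on $k_0$.

\smallskip\noindent{\em Step 1: the surface.} Consider a rooted tree in which each vertex of generation $k$ has $m_k$ children. To each such vertex we attach a copy of $\Sp$ and a configuration from Lemma \ref{lem:points}, with $m=m_k$. At the root, $\theta=0$ and $p_0$ is arbitrary. At the $j$-th child of a vertex, $p_0$ is the point $p_j$ of the parent, and $\theta=m_k/m_{k-1}\in[1,2]$, where $k$ is the generation of the child. Each edge thus has a point $p$ and a number $t>0$, which equals $t_j$ for the parent and $-t_0$ for the child.

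On a given sphere, let $\xi_j,\varrho_j,\iota_j$ be the objects associated with $p_j$ and $t=|t_j|$. Define
$$\Delta_j=\{|\xi_j|<c_0|t_j|^{1/2}\},\qquad S=\Sp\setminus\bigcup_j\{|\xi_j|<|t_j|\}.$$
Here $c_0$ is a small absolute constant, so that $p_j$ is the point of the configuration nearest to each point of $\Delta_j$. We call $S$ a {\em sheet}. Gluing the sheets along their boundary circles, with the maps $\iota$ as transition maps, we get a connected surface $M$ with a conformal structure. Its first homology is generated by these circles.

\smallskip\noindent{\em Step 2: the problem on one sphere.} Let $B$ be a constant to be chosen. Suppose that we are given:
\begin{itemize}
\item $\beta\in\Hq$ with $|\beta-1|\leq1/2$;
\item a holomorphic $g$ on $\Delta_0$ with $|g|\leq B$ and $|g(0)-\beta|\leq m^{-1/2}$;
\item holomorphic $\phi_j$ on $\Delta_j$, $j\geq1$, with $|\phi_j|\leq B$ and $\phi_j(0)=0$.
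\end{itemize}
For $y\in\Hq^m$ with $|y|\leq1$, put $q_j=\beta+y_j$ and $f_j=q_j+\phi_j$, and consider
\begin{equation}\label{eq:psi}
\psi(x)=t_0\Gamma_{p_0}(x)g(\iota_0\xi_0)+\sum_{j\geq1}t_j\Gamma_{p_j}(x)f_j(\iota_j\xi_j).
\end{equation}
At the root the first term is absent. The terms equal $-\varrho_0g^\sharp$ and $\varrho_jf_j^\sharp$, and they are smooth at the antipodes of the $p_j$. So $\psi$ is a spinor near $S$. Let $R_i$ be the holomorphic function on $\Delta_i$ obtained by omitting the $i$-th term of \eqref{eq:psi} and multiplying on the left by $\varrho_i^{-1}$. At the root, $R_0(0)$ means $\psi(p_0)$.

By the Schwarz lemma, outside $\Delta_j$ we have $|\phi_j(\iota_j\xi_j)|\leq CB/m$, and the same holds for $g-g(0)$ outside $\Delta_0$. Also, $|t_0\Gamma_{p_0}|\leq Cm^{-1/2}$ outside $\Delta_0$. Thus \eqref{eq:count} gives $|R_i|\leq C_0+CBm^{-1/2}$, with $C_0$ absolute. We fix $B=2C_0+2$, so that for large $m$
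\begin{equation}\label{eq:R}
|R_i|\leq B/2.
\end{equation}
The same estimates and Lemma \ref{lem:points}(b) give
$$R_i(0)=\beta+(Ty)_i+\epsilon_i,$$
where $\epsilon_i=O(1/m)$ does not depend on $y$. With mean values taken over $|\xi_j|=t_j$, we have
$$[\bar f_jR_j]=\bar q_jR_j(0)+\sigma_j,\qquad\sigma_j=[\bar\phi_j(R_j-R_j(0))].$$
The quantity $\sigma_j$ is affine in $y$, and it is $O(1/m)$ for $|y|\leq1$ by the Schwarz lemma. Its Lipschitz constant is therefore $O(1/m)$ too.

We look for $y$ and $\lambda\in\Hq$ such that
\begin{equation}\label{eq:system}
R_0(0)=\beta,\qquad[\bar f_jR_j]=|q_j|^2+\bar\beta\lambda\quad(j\geq1).
\end{equation}
These equations can be written as $(Ty)_0=-\epsilon_0$ and
$$(Ty)_j-y_j-\lambda=-\epsilon_j-\bar\beta^{-1}\big(\bar y_j((Ty)_j-y_j+\epsilon_j)+\sigma_j\big).$$
The right-hand sides are $O(1/m+|y|^2)$, with derivatives $O(1/m+|y|)$. By Lemma \ref{lem:linear} and the contraction principle, there is a unique solution in a ball of radius $C/m$, and it depends continuously on the data. It satisfies
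\begin{equation}\label{eq:sol}
|q_j-\beta|+|R_j(0)-q_j|\leq C/m.
\end{equation}

\smallskip\noindent{\em Step 3: matching.} Let $\mathcal C$ be the set of families $(\phi)$, indexed by the edges of the tree, of holomorphic functions on the corresponding disks $\Delta$, with $|\phi|\leq B$ and $\phi(0)=0$. It is convex, and it is compact in the product of the topologies of locally uniform convergence.

Given such a family, we apply Step 2 one generation at a time. At the root we take $\beta=1$. At the $j$-th child of a vertex we take $\beta=q_j$ and $g=R_j$, as computed at the parent. These data are admissible by \eqref{eq:R}, \eqref{eq:sol} and the smallness of $\sum1/m_k$. We then assign to each edge the function $R_0-R_0(0)$ computed at its child. By \eqref{eq:R}, this defines a map $\mathcal C\to\mathcal C$. Each of its components depends continuously on finitely many of the $\phi$, so the Schauder--Tychonoff theorem gives a fixed point.

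At the fixed point, the first equation in \eqref{eq:system} shows that the function $R_0$ of the $j$-th child equals the function $f=f_j$ of the parent. Near their common circle, $\varrho^{-1}\psi$ is then $g+f^\sharp$ for the parent and $f-g^\sharp$ for the child. By Lemma \ref{lem:neck}, the forms $\bar\psi\,dx\,\psi$ fit together into a smooth closed and coclosed form on $M$. By the same lemma and \eqref{eq:system}, on each sheet its periods around $p_1,\ldots,p_m$ are equal. By Stokes' theorem, their sum is zero at the root, and is the opposite of the period around $p_0$ elsewhere. By induction, all periods vanish. We obtain a harmonic map $X:M\to\R^3$ with $dX=\bar\psi\,dx\,\psi$ on each sheet.

\smallskip\noindent{\em Step 4: boundedness.} Fix a sheet $S$, and let $u$ and $D$ be as in Lemma \ref{lem:points}. On $S$ we have $D\geq1/m$ and $\sum_j|t_j\Gamma_{p_j}|\leq C$. By \eqref{eq:sol} and the Schwarz lemma, the last factor of the $j$-th term of \eqref{eq:psi} is $\beta+O(m^{-1}+m^{-3/2}|x-p_j|^{-1})$. Hence
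\begin{equation}\label{eq:approx}
\psi=(1+x\times\nabla u)\beta+O(m^{-1}+m^{-5/2}D^{-2}).
\end{equation}
The error is $O(m^{-1/2})$, and $|1+x\times\nabla u|\geq1$. So $1/4\leq|\psi|\leq C$, and $X$ is a minimal immersion.

Subtract a constant from $u$ so that $|u|\leq Cm^{-1}\log m$ on $S$. With $V=x\times\nabla u$, we have $dx\,V-V\,dx=2x\,du$, and so
\begin{equation}\label{eq:exact}
(1-V)\,dx\,(1+V)=d\big((1+2u)x\big)+O(|u|+|\nabla u|^2).
\end{equation}
Since $|\Delta u|\leq1$ away from the $p_j$, Lemma \ref{lem:points}(c) and the interior gradient estimate on disks of radius $\min\{D/2,m^{-1/2}\}$ give
$$|\nabla u|\leq Cm^{-1}(\log m)(D^{-1}+\sqrt m).$$
Any two points of $S$ can be joined in $S$ by at most two radial segments in the disks $\Delta_j$ and a path of length at most $C$ outside these disks. Integrating \eqref{eq:approx} and \eqref{eq:exact} along such a path, we obtain
$$\operatorname{osc}_S\,(X-\bar\beta x\beta)\leq Cm^{-1}\log^2m.$$
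Across a boundary circle, $X$ and $x$ are continuous, while $\beta$ jumps by $O(1/m)$. Since $\sum_km_k^{-1}\log^2m_k<\infty$, the map $X$ is bounded.

\smallskip\noindent{\em Step 5: completeness and curvature.} On each sheet, the induced metric is uniformly comparable to the round one. A path from the root to a sheet of generation $k\geq2$ must cross, in each generation $1\leq j<k$, an annulus $S\cap\Delta_0$ of width at least $cm_j^{-1/2}$. With the base point on the root sheet, it follows that
$$r\geq c\sum_{j=1}^{k-1}m_j^{-1/2}\geq\frac{c\sqrt k}{\log^2k}$$
in generation $k$. Each generation consists of finitely many compact sheets, so $M$ is complete. The same inequality gives $m_k\leq C(1+r)^2\log^8(2+r)$. Differentiating \eqref{eq:psi}, we get $|\nabla\psi|\leq Cm_k$ on a sheet of generation $k$. The normal is $\psi^{-1}x\psi$, so $|A|\leq Cm_k$ and $K\geq-Cm_k^2$ there. This is the required bound.
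\end{proof}

Combining Corollary \ref{cor:H} with Theorems \ref{thm:R4} and \ref{thm:tree}, we obtain the critical exponents.

\begin{corollary}\label{cor:exp}
Let $n\geq3$ and $\alpha\geq0$. A complete bounded immersed minimal surface with $K\geq-C(1+r)^\alpha$, for some $C>0$, exists in $\R^n$ if and only if one of the following holds:
\begin{enumerate}[$(a)$]
\item $n=3$ and $\alpha>4$.
\item $n\geq4$ and $\alpha>2$.
\end{enumerate}
\end{corollary}

\end{document}
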